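\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[mathscr]{eucal}

\title{\bf Hessian continuity beyond the Cordes condition \\ in nonvariational elliptic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\maketitle

\begin{abstract}
By the theory of Cordes and Nirenberg, solutions of a nonconvex elliptic equation $F(D^2u)=0$ are classical when $DF$ stays at a small Hilbert--Schmidt distance from the identity. We prove that this distance may be arbitrarily large, provided $DF-I$ is small in operator norm. Neither the required smallness nor the H\"older exponent of the Hessian depends on the dimension $d$. In particular, all equations with ellipticity ratio up to $1+c\sqrt{\log d/(d\log\log d)}$ have $C^{2,\alpha}$ solutions, whereas the Cordes condition stops at $1+O(d^{-1/2})$. The result is nonlinear in nature: in the new range, solutions of the linearized equation need not even be Lipschitz. The proof rests on an approximate mean value property of the Hessian, which plays the part that convexity plays in the Evans--Krylov theorem.
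\end{abstract}

\section{Introduction}

The Schauder theory of fully nonlinear equations $F(x,D^2u)=f(x)$ is a conditional theory. Caffarelli's theorem \cite{C1,CC} gives H\"older continuity of the Hessian if the data are H\"older continuous and the equation with frozen coefficients obeys an estimate
\begin{equation}\label{H1}
F(D^2u)=0 \text{ in } B_1\subset\R^d \quad\Longrightarrow\quad \|u\|_{C^{2,\alpha}(B_{1/2})}\le \Theta\,\|u\|_{L^\infty(B_1)}.
\end{equation}
Teixeira \cite{T} showed that at Hessian degenerate points, where $D^2u=0$, the H\"older exponent of the coefficients ceases to matter: for a homogeneous equation, the only limit to the regularity there is the exponent in \eqref{H1}. Both results thus lead to the question of which operators satisfy \eqref{H1}.

The estimate holds in the plane \cite{N}, for convex or concave operators \cite{E,K}, and for some operators of special structure \cite{CaC}. It fails in general. Nadirashvili and Vl\u{a}du\c{t} \cite{NV} found nonclassical solutions in dimension twelve, and such solutions are now known in dimensions five \cite{NTV} and four \cite{Kim}.

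For an operator with no particular structure, the available criterion is closeness to the Laplacian. Cordes \cite{Co} proved $C^{1,\alpha}$ estimates for linear equations with measurable coefficients when a multiple of the coefficient matrix lies within a certain Hilbert--Schmidt distance, less than one, from the identity. Applying this to the derivatives of $u$ gives \eqref{H1}. See \cite{BW,G,H,WN} for versions of this principle for viscosity solutions. In terms of the ellipticity constants, the Cordes condition requires
\[
\Lambda/\lambda\le 1+O(d^{-1/2}).
\]
For linear equations this order cannot be improved, as Theorem \ref{sharp} below shows.

We prove here that the nonlinear theory goes further. The Cordes condition may be violated by any amount, as long as the violation is spread over many directions. As an illustration, consider an Isaacs equation
\[
\inf_i\sup_j\ \Big\{\Delta u+\frac{100}{\sqrt d}\,\tr(R_{ij}D^2u)\Big\}=0,
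\]
where the $R_{ij}$ are arbitrary symmetric orthogonal matrices. Its coefficients are at Hilbert--Schmidt distance $100$ from the identity, and solutions of linear equations with such coefficients need not be of class $C^{0,1/1000}$. We show that for all large $d$ its solutions are nevertheless of class $C^{2,\alpha}$, with $\alpha$ independent of $d$.

Throughout, $|\cdot|$ is the Euclidean (Hilbert--Schmidt) norm of a vector, matrix or tensor, $\|\cdot\|_{\op}$ is the operator norm, and $M:M'=\tr(M^TM')$. Set
\[
\mathscr S(\kappa,\eps):=\{S\in\Sym(d)\ :\ |S|\le\kappa,\ \|S\|_{\op}\le\eps\}.
\]
We write $F\in\mathscr F(\kappa,\eps)$ if $F\colon\Sym(d)\to\R$ satisfies
\begin{equation}\tag{H}\label{H}
|F(M)-F(M')-\tr(M-M')|\le\max_{S\in\mathscr S(\kappa,\eps)}S:(M-M')
\end{equation}
for all $M,M'$. Equivalently, $F$ is Lipschitz and $DF-I\in\mathscr S(\kappa,\eps)$ almost everywhere. No convexity or differentiability is assumed. Our main result is the following.

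\begin{theorem}\label{main}
There is an absolute constant $A\ge1$ with the following property. Given $\kappa\ge2$, put
\[
\alpha:=\kappa^{-A\kappa^2},\qquad \eps:=\alpha^{A}.
\]
Then, in every dimension $d$ and for every $F\in\mathscr F(\kappa,\eps)$, each bounded viscosity solution of $F(D^2u)=0$ in $B_1$ is of class $C^{2,\alpha}$. Moreover, \eqref{H1} holds with $\Theta$ depending only on $d$ and $\kappa$.
\end{theorem}

Some smallness in operator norm is necessary. Indeed, adding the Laplacian in $d-5$ further variables to the equation of \cite{NTV} gives, in every dimension $d\ge5$, a uniformly elliptic equation with a nonclassical solution and with $|DF-I|$ bounded by an absolute constant.

Theorem \ref{main} has a consequence that involves the ellipticity constants only.

\begin{corollary}\label{ratio}
There is an absolute constant $c>0$ with the following property. Let $d\ge3$, and suppose that $\lambda\tr P\le F(M+P)-F(M)\le\Lambda\tr P$ for all $M$ and all $P\ge0$, where
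\[
\frac{\Lambda}{\lambda}\le 1+c\,\sqrt{\frac{\log d}{d\,\log\log d}}\,.
\]
Then viscosity solutions of $F(D^2u)=0$ are classical, and \eqref{H1} holds with $\alpha=c\,d^{-1/4}$.
\end{corollary}

For these operators the theorems of \cite{C1} and \cite{T} therefore become unconditional. To our knowledge, this is the first proof of \eqref{H1} for a class of operators defined by their ellipticity constants alone in which the linearized equations have no gradient estimate. The next result establishes that failure, and it shows that the exponent in Theorem \ref{main} is nearly optimal, even at a Hessian degenerate point.

\begin{theorem}\label{sharp}
Let $\kappa\ge8$, let $d>\kappa^2$ be even, and put $k=\kappa/\sqrt d$ and $J=\mathrm{diag}(I_{d/2},-I_{d/2})$. Consider
\[
F(M)=\tr M+k\,|J:M|,
\]
which belongs to $\mathscr F(\kappa,k)$. For some $0<\mu\le e^{-\kappa^2/64}$ the following hold.
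\begin{enumerate}
\item[(i)] The equation $F(D^2u)=0$ has a nonzero classical solution $u$ in $\R^d$ that is homogeneous of degree $2+\mu$.
\item[(ii)] The linearized equation $DF(D^2u):D^2v=0$ is satisfied almost everywhere by a nonzero $v\in W^{2,2}_{\rm loc}(\R^d)$ that is homogeneous of degree $\mu$. This $v$ satisfies the corresponding Pucci inequalities in the viscosity sense.
\end{enumerate}
\end{theorem}

Thus, for large $\kappa$, the best exponent in Theorem \ref{main} lies between $e^{-A\kappa^2\log\kappa}$ and $e^{-\kappa^2/64}$. Likewise, up to the factor $\sqrt{\log\log d}$, the range in Corollary \ref{ratio} is the largest in which \eqref{H1} can hold with an exponent that is a power of $d$. We do not know whether $C^2$ regularity, with a smaller exponent, persists for larger ratios.

Let us describe the mechanism. An operator in $\mathscr F(\kappa,\eps)$ differs from the Laplacian only through the components $N:D^2u$ with $|N|\le1$ and $\|N\|_{\op}\le\eps$. For such $N$, at points $y$ that are typical for a Gaussian measure, $N:D^2u(y)$ is close to the first order quantity $\nabla u(y)\cdot Ny$, after a quadratic polynomial is subtracted from $u$. An entropy bound transfers this fact to the diffusion generated by the linearized operator. Along that diffusion both $\nabla u$ and $y$ are martingales, and it follows that $N:D^2u$ is almost a martingale. In other words, these second derivatives almost solve the linearized equation, although $F$ is not convex.

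Several tools are borrowed. The dimension-free bounds in Lemma \ref{heat} are of the kind used for Schauder estimates in Hilbert spaces \cite{PZ}. The drift in Lemma \ref{coupling} follows the method of Eldan, Mikulincer and Zhai \cite{EMZ}. Lemma \ref{div} is a finite dimensional case of the change of variables formula on Wiener space \cite{UZ}. The blow-up argument is Simon's \cite{Simon}. Theorem \ref{sharp} adapts to high dimensions a four dimensional construction of Fern\'andez-Real \cite{FR}.

\section{Proof}

\subsection{Entire solutions}

We first isolate the properties of the functions that arise as blow-up limits. Let $\kappa,\alpha,\eps$ be as in Theorem \ref{main}, with $A$ still to be chosen.

In Subsections 2.1--2.4, the letter $C$ denotes absolute constants, independent of $A$, and $K$ denotes positive quantities bounded by $\alpha^{-C}$. Both may change from line to line. In particular, $C$, $\kappa$ and $1/\alpha$ are quantities of type $K$. Only finitely many of them occur, so by taking $A$ large we may assume that each satisfies
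\begin{equation}\label{small}
K\eps^{1/4}\le\alpha .
\end{equation}

We write $\|\cdot\|_p$ for the $L^p$ norm of a random variable, $\gamma_x$ for the standard Gaussian measure centered at $x$, and $\gamma=\gamma_0$. We use the Gaussian Poincar\'e inequality $\mathrm{Var}_\gamma f\le\int|Df|^2d\gamma$, which also holds for vector valued $f$.

Consider the norm
\[
|M|_*:=\max_{N\in\mathscr S(1,\eps)}N:M
\]
on $\Sym(d)$. We call $u\in C^2(\R^d)$ \emph{admissible} if, with $W:=D^2u$, the following hold.
\begin{itemize}
\item[(A1)] $|W(x)-W(y)|_*\le|x-y|^\alpha$ for all $x,y$.
\item[(A2)] $|\Delta u(x)-\Delta u(y)|\le\kappa|x-y|^\alpha$ for all $x,y$.
\item[(A3)] For each $x$ there is, on some filtered probability space carrying a Brownian motion $\beta$, a process
\[
Y_t=x+\int_0^t\sigma_s\,d\beta_s,\qquad \sigma_s=\sigma_s^T>0,\qquad \sigma_s^2-I\in\mathscr S(\kappa,\eps),
\]
such that $\nabla u(Y_t)$ is a martingale.
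\end{itemize}
We refer to $Y$ as a \emph{diffusion from $x$}. Note that $|\sigma-I|\le\kappa$, and that $\|\sigma\|_{\op}$ and $\|\sigma^{-1}\|_{\op}$ are at most $\sqrt2$. In particular,
\begin{equation}\label{close}
\|Y_1-x-\beta_1\|_2\le\kappa .
\end{equation}
Admissibility is preserved by the rescalings $u\mapsto r^{-2-\alpha}u(x_0+r\,\cdot)$, under which $Y_t$ becomes $r^{-1}(Y_{r^2t}-x_0)$.

The core of the proof is the following statement.

\begin{proposition}\label{liouville}
If $A$ is large enough, there is $\theta>0$ such that every admissible $u$ satisfies
\[
|W(x)-W(y)|_*\le(1-\theta/2)\,|x-y|^\alpha\qquad\text{for all }x,y.
\]
\end{proposition}

From now until the end of Subsection 2.4, $u$ is admissible. Let $P_tf(x)=\int f(x+\sqrt t\,z)\,d\gamma(z)$ and $W_t:=P_tW$. Condition (A2) controls $W_t$ in the Hilbert--Schmidt norm.

\begin{lemma}\label{heat}
For $0\le s<t$, at every point of $\R^d$,
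\begin{align}
|\nabla P_tu-\nabla u|&\le C\kappa\, t^{(1+\alpha)/2},\label{h1}\\
|W_t-W_s|&\le C\kappa\int_s^t\tau^{\alpha/2-1}\,d\tau,\label{h2}\\
|DW_t|&\le C\kappa\, t^{(\alpha-1)/2}.\label{h3}
\end{align}
\end{lemma}

\begin{proof}
Let $g=\Delta u$ and $L=\kappa t^{(\alpha-1)/2}$. The function $\tilde g(x)=\inf_y\{g(y)+L|x-y|\}$ is $L$-Lipschitz, and $0\le g-\tilde g\le\kappa t^{\alpha/2}$ by (A2). By the Poincar\'e inequality, $g(x+\sqrt t\,\cdot)$ has standard deviation at most $2\kappa t^{\alpha/2}$ under $\gamma$. Expanding in Hermite polynomials, we get
\[
\sum_{j\ge1}\frac{t^j}{j!}\,|D^jP_tg(x)|^2=\mathrm{Var}_\gamma\, g(x+\sqrt t\,\cdot)\le4\kappa^2t^\alpha .
\]
Hence $|D^jP_tg|\le C\kappa t^{(\alpha-j)/2}$ for $j=1,2,3$. Now $\partial_tD^jP_tu=\frac12D^jP_tg$. Integrating over $(0,t)$ with $j=1$ gives \eqref{h1}, and integrating over $(s,t)$ with $j=2$ gives \eqref{h2}. Since $W$ is globally H\"older continuous by (A1), we have $DW_T\to0$ as $T\to\infty$. Integrating over $(t,\infty)$ with $j=3$ therefore gives \eqref{h3}.
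\end{proof}

\subsection{Gaussian approximations}

Our next step is to compare the law of a diffusion with the Gaussian. We write $\Ent(\cdot\,|\,\cdot)$ for relative entropy and use the standard inequality
\begin{equation}\label{DV}
\int f\,d\nu\le\Ent(\nu\,|\,\nu')+\log\int e^f\,d\nu' .
\end{equation}
We also use the following bound \cite[Proposition 1]{L}: if $\beta$ is a Brownian motion and $b$ is adapted, then the law of $\beta_1+\int_0^1b_s\,ds$ has entropy at most $\frac12\E\int_0^1|b_s|^2ds$ relative to $\gamma$.

\begin{lemma}\label{coupling}
Let $Y$ be a diffusion from $0$, and let $0<\eta\le1$.
\begin{enumerate}
\item[(i)] There is a random vector $X$ such that
\[
\E|X-Y_1|^2\le\kappa^2\eta,\qquad \Ent(\mathrm{law}\,X\,|\,\gamma)\le\kappa^2\log(2/\eta).
\]
\item[(ii)] There are a probability measure $\QQ$ and a random vector $X$, with law $\gamma$ under $\QQ$, such that
\[
\E_\QQ|X-Y_1|^2\le\kappa^2\eta,\qquad \Ent(\QQ\,|\,\PP)\le\kappa^2\log(2/\eta).
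\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $T=1+\eta$.

(i) Let $b_s=\int_0^s(T-r)^{-1}(\sigma_r-I)\,d\beta_r$. It\^o's isometry and integration by parts give
\begin{equation}\label{bridge}
\E|b_s|^2\le\frac{\kappa^2}{T-s},\qquad \eta\, b_1=\int_0^1(\sigma_s-I)\,d\beta_s-\int_0^1b_s\,ds .
\end{equation}
Thus $X:=\beta_1+\int_0^1b_s\,ds=Y_1-\eta b_1$ has the required properties.

(ii) Now let $b$ solve the linear equation
\[
(T-s)\,db_s=(\sigma_s-I)\big(d\beta_s+\sigma_s^{-1}b_s\,ds\big),\qquad b_0=0 .
\]
By Gronwall's inequality, $\sup_{s\le1}|b_s|$ is bounded by a constant times the supremum of the martingale used in (i), and that supremum has Gaussian tails. So Novikov's condition holds for $\sigma^{-1}b$ on each interval of a fine partition of $[0,1]$, and Girsanov's theorem applies \cite[Corollary 3.5.14]{KS}. We obtain a probability measure $\QQ$ under which $\tilde\beta_t=\beta_t+\int_0^t\sigma_s^{-1}b_s\,ds$ is a Brownian motion on $[0,1]$.

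Since $(T-s)\,db_s=(\sigma_s-I)\,d\tilde\beta_s$, the relations \eqref{bridge} hold with $\QQ$ and $\tilde\beta$ in place of $\PP$ and $\beta$. Hence
\[
Y_1=\int_0^1\sigma_s\,d\tilde\beta_s-\int_0^1b_s\,ds=\tilde\beta_1+\eta b_1,
\]
and $\Ent(\QQ\,|\,\PP)=\frac12\E_\QQ\int_0^1|\sigma_s^{-1}b_s|^2ds\le\kappa^2\log(T/\eta)$. Take $X=\tilde\beta_1$.
\end{proof}

The next lemma turns smallness in operator norm into a concentration estimate.

\begin{lemma}\label{div}
Let $N\in\mathscr S(1,\eps)$, and let $U\colon\R^d\to\R^d$ be Lipschitz, with $|U|\le R$ and $|DU|\le3R$. Put
\[
\delta_U(y):=\tr(N\,DU(y))-U(y)\cdot Ny .
\]
Then every random vector $X$ of finite entropy satisfies
\[
\E|\delta_U(X)|\le6\eps R\,\big(\Ent(\mathrm{law}\,X\,|\,\gamma)+2\big).
\]
\end{lemma}

\begin{proof}
Let $\ell=\pm1/(6\eps R)$. Then $|\ell N\,DU|\le\frac12$ and $|\ell NU|\le\frac16$, so $y\mapsto y+\ell NU(y)$ is a bi-Lipschitz bijection of $\R^d$. Changing variables in the Gaussian integral gives
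\[
1=\int\det(I+\ell N\,DU)\,\exp\Big(-\ell\,U\cdot Ny-\tfrac12|\ell NU|^2\Big)\,d\gamma .
\]
For a matrix with $|Q|\le\frac12$, the power series of the logarithm gives $\log\det(I+Q)\ge\tr Q-|Q|^2$. Hence $\int e^{\ell\delta_U}d\gamma\le e^{1/4+1/72}<\frac32$ for both signs of $\ell$. It follows that $\int e^{|\ell\delta_U|}d\gamma\le3$, and we conclude by \eqref{DV}.
\end{proof}

\subsection{A mean value property for the Hessian}

Fix $N\in\mathscr S(1,\eps)$ and put
\[
\Phi:=N:W .
\]
By (A1), $|\Phi(x)-\Phi(y)|\le|x-y|^\alpha$. In this subsection we show that $\Phi$ is almost a martingale along every diffusion.

Let $Y$ be a diffusion from $0$. Let $M$ be either $W(0)$ or $W_2(0)$, and define
\[
V(y):=\nabla u(y)-\nabla u(0)-My,\qquad \Xi(y):=\Phi(y)-N:M-V(y)\cdot Ny,
\]
\[
h(y):=|W_1(y)-W_2(0)| .
\]

We begin with some moment bounds. By \eqref{h3}, $h$ is $C\kappa$-Lipschitz. Since $\E W_1(\beta_1)=W_2(0)$, the Poincar\'e inequality and \eqref{close} give
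\begin{equation}\label{hmom}
\|h(\beta_1)\|_2\le C\kappa,\qquad\|h(Y_1)\|_2\le C\kappa^2 .
\end{equation}
By \eqref{h2}, for either choice of $M$,
\begin{equation}\label{DVbound}
|DV|=|W-M|\le h+K\quad\text{in }\R^d .
\end{equation}
Hence $\|W(Y_1)-W(0)\|_2\le K$. Applying this to the rescalings of $u$, we find
\begin{equation}\label{Wmom}
\|W(Y_t)-W(0)\|_2\le Kt^{\alpha/2}\qquad\text{for all }t>0 .
\end{equation}

Next we claim that
\begin{equation}\label{ito}
V(Y_t)=\int_0^t(W(Y_s)-M)\,\sigma_s\,d\beta_s .
\end{equation}
Indeed, for a partition $(t_i)$ of $[0,t]$, the quantities
\[
V(Y_{t_{i+1}})-V(Y_{t_i})-DV(Y_{t_i})(Y_{t_{i+1}}-Y_{t_i})
\]
are martingale differences by (A3), and they are $O(|Y_{t_{i+1}}-Y_{t_i}|^{1+\alpha})$. Their sum therefore tends to zero in $L^2$ with the mesh, which proves \eqref{ito}.

From \eqref{Wmom} and \eqref{ito} we get $\|V(Y_1)\|_2\le K$. Also $\|V(\beta_1)\|_2\le K$: the mean is bounded by \eqref{h1}, and the variance by the Poincar\'e inequality, \eqref{hmom} and \eqref{DVbound}. The martingales $NY$ and $N\beta$ have total quadratic variation at most $2$ on $[0,1]$, so It\^o's formula bounds their fourth moments by an absolute constant. With H\"older's inequality we conclude that, for both $\xi=Y_1$ and $\xi=\beta_1$,
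\begin{equation}\label{moms}
\|h(\xi)\|_2+\|V(\xi)\|_2+\|\Xi(\xi)\|_{4/3}\le K,\qquad\|N\xi\|_4\le C .
\end{equation}

In $L^1$, the function $\Xi$ is much smaller than these bounds suggest.

\begin{lemma}\label{key}
We have $\E|\Xi(Y_1)|+\E|\Xi(\beta_1)|\le K\eps^{1/4}$.
\end{lemma}

\begin{proof}
Put $R=\eps^{-1/2}$. Let $\pi$ be the nearest point projection onto the closed ball of radius $R$, and define
\[
U:=\min\{1,(2-h/R)^+\}\ \pi(V).
\]
Then $|U|\le R$. By \eqref{DVbound} and \eqref{small},
\[
|DU|\le(2R+K)+R\cdot C\kappa/R\le3R .
\]
On the open set $\mathcal G=\{h<R,\ |V|<R\}$ we have $U=V$, and hence $\delta_U=\Xi$.

By \eqref{moms}, $\PP(\beta_1\notin\mathcal G)\le K\eps$. Lemma \ref{div} and H\"older's inequality then give
\[
\E|\Xi(\beta_1)|\le12\eps R+\|\Xi(\beta_1)\|_{4/3}\,(K\eps)^{1/4}\le K\eps^{1/4}.
\]

To treat $Y_1$, put $r=\eps^{2/\alpha}$, and take $X$ from Lemma \ref{coupling}(i) with $\eta=\eps r^2/\kappa^2$. The entropy of $X$ is at most $K\log(1/\eps)$. By Chebyshev's inequality, the event
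\[
E=\{h(Y_1)\le R/2,\ \ |V(Y_1)|\le R/2,\ \ |NY_1|\le R,\ \ |X-Y_1|\le r\}
\]
has probability at least $1-K\eps$. On $E$ we have $h<R$, and so $|DV|\le2R$, along the segment from $Y_1$ to $X$. Since $r\le\eps^4$, it follows that on $E$ we have $X\in\mathcal G$ and
\[
|\Xi(Y_1)-\Xi(X)|\le r^\alpha+3R^2r\le4\eps^2 .
\]
Therefore
\begin{align*}
\E|\Xi(Y_1)|&\le\E|\delta_U(X)|+4\eps^2+\|\Xi(Y_1)\|_{4/3}\,\PP(E^c)^{1/4}\\
&\le K\eps^{1/2}\log(1/\eps)+4\eps^2+K\eps^{1/4}\le K\eps^{1/4}.\qedhere
\end{align*}
\end{proof}

We can now prove the mean value property.

\begin{lemma}\label{mean}
If $Y$ is a diffusion from $x$, then $|\E\Phi(Y_1)-\Phi(x)|\le K\eps^{1/4}$.
\end{lemma}

\begin{proof}
We may assume that $x=0$. Take $M=W(0)$, and set
\[
\varphi(t)=\E\Phi(Y_t)-\Phi(0),\qquad\psi(t)=\E\big[V(Y_t)\cdot NY_t\big].
\]
Lemma \ref{key}, applied to $t^{-1-\alpha/2}u(\sqrt t\,\cdot)$, gives
\begin{equation}\label{m1}
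|\varphi(t)-\psi(t)/t|\le K\eps^{1/4}t^{\alpha/2}.
\end{equation}
On the other hand, by \eqref{ito},
\[
\psi(t)=\int_0^t\E\tr\big[(W(Y_s)-W(0))\,\sigma_s^2N\big]\,ds .
\]
Since $|(\sigma_s^2-I)N|\le\kappa\eps$, the bound \eqref{Wmom} yields
\begin{equation}\label{m2}
|\psi'(t)-\varphi(t)|\le K\eps\,t^{\alpha/2}\qquad\text{for almost every }t .
\end{equation}
Adding \eqref{m1} and \eqref{m2}, we obtain $|(\psi/t)'|\le K\eps^{1/4}t^{\alpha/2-1}$. Moreover $\psi(t)/t\to0$ as $t\to0$, by \eqref{Wmom} and \eqref{m1}. Integration over $(0,1)$ costs a factor $2/\alpha$, which is of type $K$. Thus $|\psi(1)|\le K\eps^{1/4}$, and \eqref{m1} at $t=1$ finishes the proof.
\end{proof}

\subsection{Improvement of oscillation}

To exploit Lemma \ref{mean}, we need the diffusion to come close, with definite probability, to the values that $\Phi$ takes on a set of substantial Gaussian measure. It is essential that this probability is bounded below independently of $A$.

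\begin{lemma}\label{overlap}
There is an absolute constant $A_0$ such that, with $\theta:=\kappa^{-A_0\kappa^2}$ and $A$ large, the following holds. If $Y$ is a diffusion from $x$ and $\gamma_x(\Phi\le m)\ge\frac1{11}$, then
\[
\PP\big(\Phi(Y_1)\le m+\tfrac15\big)\ge\theta .
\]
\end{lemma}

\begin{proof}
Assume that $x=0$, take $M=W_2(0)$, and put
\[
Z(y):=N:M+V(y)\cdot Ny=\Phi(y)-\Xi(y).
\]
Let $\eta=\kappa^{-C_1}$, with $C_1\ge2$ to be chosen, and take $\QQ$ and $X$ from Lemma \ref{coupling}(ii). We use \eqref{hmom}, \eqref{moms}, Lemma \ref{key} and Markov's inequality. They show that outside an event of $\QQ$-probability at most $\frac1{40}$,
\begin{equation}\label{good}
\begin{gathered}
|X-Y_1|\le C\kappa\sqrt\eta,\qquad h(X)\le C\kappa,\qquad |NX|\le C,\\
|V(X)|\le K,\qquad|\Xi(X)|\le\tfrac1{20}.
\end{gathered}
\end{equation}

Suppose that \eqref{good} holds. Then $|NY_1|\le C$, and $h\le C\kappa$ along the segment from $X$ to $Y_1$. On that segment, \eqref{h2} gives
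\[
|W_\eta-M|\le h+|W_\eta-W_1|\le C\kappa\log(1/\eta).
\]
By \eqref{h1}, replacing $\nabla u$ by $\nabla P_\eta u$ changes $V$ by at most $C\kappa\sqrt\eta$. Hence
\[
|V(Y_1)-V(X)|\le C\kappa^2\sqrt\eta\,\log(1/\eta),
\]
and therefore
\begin{align*}
|Z(Y_1)-Z(X)|&\le|V(Y_1)-V(X)|\,|NY_1|+\eps\,|V(X)|\,|Y_1-X|\\
&\le C\kappa^2\sqrt\eta\,\log(1/\eta)+K\eps .
\end{align*}
The constant $C$ here does not depend on $C_1$. We fix the absolute constant $C_1$ so that the first term is at most $\frac1{40}$ for all $\kappa\ge2$. The second term is at most $\frac1{40}$ by \eqref{small}, if $A$ is large.

Consequently, the event $E=\{Z(Y_1)\le m+\frac1{10}\}$ satisfies $\QQ(E)\ge\frac1{11}-\frac1{40}>\frac1{20}$. Applying \eqref{DV} to $f=\mathbf 1_E\log(1/\PP(E))$, we get
\[
\log\frac1{\PP(E)}\le20\big(\kappa^2\log(2/\eta)+\log2\big).
\]
So $\PP(E)\ge2\theta$ for a suitable absolute constant $A_0$. Finally, Lemma \ref{key} and \eqref{small} give
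\[
\PP\big(|\Xi(Y_1)|>\tfrac1{10}\big)\le K\eps^{1/4}\le\alpha\le\theta
\]
when $A\ge A_0$. Since $\Phi=Z+\Xi$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{liouville}]
By scaling, it suffices to show that $\Phi(x)-\Phi(y)\le1-\theta/2$ whenever $|x-y|=1$ and $N\in\mathscr S(1,\eps)$. Let $Y$ and $Y'$ be diffusions from $x$ and $y$, respectively. Choose quantiles $s_+$ and $s_-$ such that
\begin{gather*}
\PP(\Phi(Y_1)>s_+)\le\alpha^2\le\PP(\Phi(Y_1)\ge s_+),\\
\PP(\Phi(Y'_1)<s_-)\le\alpha^2\le\PP(\Phi(Y'_1)\le s_-).
\end{gather*}

Let $\rho$ be the distance to a closed set that contains $Y_1$ with probability at least $p>0$. The Poincar\'e inequality and \eqref{close} give $\|\rho(Y_1)-\int\rho\,d\gamma_x\|_2\le1+\kappa\le2\kappa$. Since $\rho(Y_1)=0$ with probability at least $p$, we deduce that
\begin{equation}\label{dist}
\int\rho\,d\gamma_x\le\frac{2\kappa}{\sqrt p},\qquad\|\rho(Y_1)\|_2\le\frac{4\kappa}{\sqrt p}.
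\end{equation}
The same holds for $Y'$ and $\gamma_y$. We use \eqref{dist} twice.

First, the distances to $\{\Phi\ge s_+\}$ and to $\{\Phi\le s_-\}$ have $\gamma_x$-means at most $2\kappa/\alpha$ and $2\kappa/\alpha+1$, respectively. These two sets are thus within distance $5\kappa/\alpha$ of each other. By (A1),
\begin{equation}\label{range}
s_+-s_-\le(5\kappa/\alpha)^\alpha\le1+C\alpha\log(1/\alpha).
\end{equation}

Second, (A1) gives $(\Phi-s_+)^+\le1+\dist(\cdot,\{\Phi\le s_+\})$. By \eqref{dist} with $p=\frac12$ and the Cauchy--Schwarz inequality,
\[
\E(\Phi(Y_1)-s_+)^+\le C\kappa\alpha .
\]
In the same way, $\E(s_--\Phi(Y_1'))^+\le C\kappa\alpha$.

Now let $m$ be a median of $\Phi$ under $\gamma_x$. Since $|x-y|=1$, the Cauchy--Schwarz inequality gives $\gamma_x(E)^2\le e\,\gamma_y(E)$ for every Borel set $E$. Hence $\gamma_y(\Phi\ge m)\ge\frac1{4e}>\frac1{11}$. We apply Lemmas \ref{mean} and \ref{overlap} at $x$ with the matrix $N$, and at $y$ with the matrix $-N$. Together with \eqref{small}, they yield
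\begin{align*}
\Phi(x)&\le s_+-\theta\,(s_+-m-\tfrac15)+C\kappa\alpha,\\
\Phi(y)&\ge s_-+\theta\,(m-\tfrac15-s_-)-C\kappa\alpha .
\end{align*}
If an expression in parentheses is negative, the corresponding inequality already follows from Lemma \ref{mean} and the two tail bounds above. Subtracting and using \eqref{range}, we obtain
\begin{align*}
\Phi(x)-\Phi(y)&\le(1-\theta)(s_+-s_-)+\tfrac25\theta+C\kappa\alpha\\
&\le1-\tfrac35\theta+C\kappa\alpha\log(1/\alpha).
\end{align*}
Recall that $\theta=\kappa^{-A_0\kappa^2}$ and $\alpha=\kappa^{-A\kappa^2}$. If $A$ is large enough, the last term is at most $\theta/10$ for all $\kappa\ge2$. This fixes $A$ and completes the proof.
\end{proof}

\subsection{From entire solutions to viscosity solutions}

The rest of the proof of Theorem \ref{main} is by compactness, and constants may now depend on $d$ and $\kappa$. The classes $\mathscr F(\kappa,\eps)$ are preserved by mollification, by locally uniform limits, and by the operations $F\mapsto t^{-1}F(M_0+t\,\cdot)$ with $t>0$. We begin with an a priori estimate.

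\begin{lemma}\label{apriori}
There is $\Theta=\Theta(d,\kappa)$ such that \eqref{H1} holds whenever $F\in\mathscr F(\kappa,\eps)$ and the solution $u$ are both smooth.
\end{lemma}

\begin{proof}
We may assume that $u$ is smooth up to the boundary. By scaling, interpolation and the standard absorption lemma \cite{Simon}, it suffices to show that for each $\delta>0$,
\[
[D^2u]_{\alpha,B_{1/2}}\le\delta\,[D^2u]_{\alpha,B_1}+C_\delta\|u\|_{L^\infty(B_1)} .
\]
Suppose this fails for some $\delta$. Then there are smooth $F_j$ and solutions $u_j$ with $[D^2u_j]_{\alpha,B_1}=1$ and $\|u_j\|_{L^\infty}\to0$. There are also points $x_j,y_j\in B_{1/2}$, at distance $r_j>0$, such that
\[
|D^2u_j(x_j)-D^2u_j(y_j)|\ge\delta r_j^\alpha .
\]
By interpolation, $\|D^2u_j\|_{L^\infty}\to0$, and so $r_j\to0$.

Let $v_j$ be $r_j^{-2-\alpha}u_j(x_j+r_j\,\cdot)$ minus its second order Taylor polynomial at the origin. It solves an equation $\tilde F_j(D^2v_j)=0$ in $B_{1/(2r_j)}$, with $\tilde F_j\in\mathscr F(\kappa,\eps)$ smooth. A subsequence converges in $C^2_{\rm loc}(\R^d)$ to a function $v$ with
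\[
0<L:=\sup_{x\ne y}\frac{|D^2v(x)-D^2v(y)|_*}{|x-y|^\alpha}<\infty .
\]
We claim that $v/L$ is admissible. This contradicts Proposition \ref{liouville} and the definition of $L$.

Condition (A1) is clear. Since $\mathscr S(\kappa,\eps)\subset\kappa\,\mathscr S(1,\eps)$, hypothesis \eqref{H} gives
\[
|\Delta v_j(x)-\Delta v_j(y)|\le\kappa\,|D^2v_j(x)-D^2v_j(y)|_*,
\]
and (A2) follows in the limit.

For (A3), take a smooth cutoff $0\le\zeta_j\le1$, supported in $B_{1/(3r_j)}$ and equal to one on $B_{1/(4r_j)}$. Put
\[
a_j=I+\zeta_j\,\big(D\tilde F_j(D^2v_j)-I\big),
\]
and let $Y^j$ solve $dY^j=a_j^{1/2}(Y^j)\,d\beta$ with $Y_0^j=x$. Differentiating the equation gives $a_j:D^2\partial_iv_j=0$ in $B_{1/(4r_j)}$ for each $i$. So $\nabla v_j(Y^j)$, stopped at the exit time from that ball, is a martingale.

These exit times tend to infinity in probability. Moreover $|\nabla v_j(y)|\le C|y|^{1+\alpha}$, and $\sup_{t\le T}|Y_t^j|$ has moments of all orders bounded uniformly in $j$. Hence, along a subsequence, $(Y^j,\langle Y^j\rangle)$ converges in law to a pair $(Y,\Gamma)$ for which $Y$, $Y\otimes Y-\Gamma$ and $\nabla v(Y)$ are martingales. As $\mathscr S(\kappa,\eps)$ is closed and convex, $\Gamma_t=\int_0^t\sigma_s^2\,ds$ with $\sigma_s$ positive symmetric and $\sigma_s^2-I\in\mathscr S(\kappa,\eps)$. By L\'evy's theorem, $\int\sigma^{-1}dY$ is a Brownian motion. This proves (A3).
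\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\tau\in[0,1]$, write $\mathscr F_\tau=\mathscr F(\tau\kappa,\tau\eps)$. Let $\mathcal T$ be the set of $\tau$ such that \eqref{H1} holds, with the constant $\Theta$ of Lemma \ref{apriori}, for every $F\in\mathscr F_\tau$ and every bounded viscosity solution. Then $\mathcal T$ is an interval containing $0$. We must show that $1\in\mathcal T$.

We use the following standard approximation \cite[Chapters 4 and 5]{CC}. Suppose that $F_j\to F$ locally uniformly within $\mathscr F_1$, that $u$ is a viscosity solution for $F$ in $B_1$, and that $r<1$. Then the viscosity solutions for $F_j$ in $B_r$ with boundary values $u$ converge uniformly to $u$. Hence \eqref{H1} passes from the operators $F_j$ to $F$. Taking $F_j=\tr+t_j(F-\tr)$ with $t_j\uparrow1$ shows that $\mathcal T$ is closed.

Let $\tau\in\mathcal T$ with $\tau<1$. We claim that there are $\tau'\in(\tau,1]$ and $\rho\in(0,\frac12)$ with the following property. If $F\in\mathscr F_{\tau'}$ and $u$ is a solution in $B_1$ with $|u|\le1$, then
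\begin{equation}\label{flat}
\sup_{B_\rho}|u-p|\le\rho^{2+\alpha/2}
\end{equation}
for some quadratic polynomial $p$ whose coefficients are bounded in terms of $\Theta$.

To see this, choose $\rho$ so that, by \eqref{H1}, solutions for operators in $\mathscr F_\tau$ satisfy \eqref{flat} with half the right-hand side. If no $\tau'$ worked, there would be counterexamples $F_j\in\mathscr F_{\tau_j}$ and $u_j$, with $\tau_j\downarrow\tau$. Touching $u_j$ from above and below by paraboloids shows that $F_j(0)$ is bounded. By the Krylov--Safonov estimate and stability, a subsequence converges locally uniformly to a solution for an operator in $\mathscr F_\tau$. This contradicts the choice of $\rho$, and the claim follows.

The function $\rho^{-2-\alpha/2}(u-p)(\rho\,\cdot)$ again solves an equation in the class $\mathscr F_{\tau'}$. We may therefore iterate \eqref{flat} at every interior point, and we find that solutions for $F\in\mathscr F_{\tau'}$ are locally $C^{2,\alpha/2}$. If $F$ is smooth, they are then smooth by the linear Schauder theory, and Lemma \ref{apriori} applies. A general $F\in\mathscr F_{\tau'}$ is the limit of its mollifications. Hence $\tau'\in\mathcal T$, and so $\mathcal T=[0,1]$.
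\end{proof}

\begin{proof}[Proof of Corollary \ref{ratio}]
With $k=(\Lambda-\lambda)/(\Lambda+\lambda)$, we have $2F/(\Lambda+\lambda)\in\mathscr F(k\sqrt d,k)$. Put
\[
\kappa^2=\frac{\log d}{4A^2\log\log d}.
\]
For $d$ larger than some absolute $d_0$, we have $2\le\kappa\le\min\{\log d,\,d^{1/4}\}$. Then
\[
\alpha\ge\eps=\kappa^{-A^2\kappa^2}\ge d^{-1/4}\ge\kappa/\sqrt d .
\]
If $c$ is small, then $k\le\kappa/\sqrt d$, and Theorem \ref{main} applies. For $3\le d\le d_0$, we decrease $c$ and apply Theorem \ref{main} with $\kappa=2$.
\end{proof}

\subsection{Sharpness}

It remains to prove Theorem \ref{sharp}. As in \cite{FR}, we glue two anisotropic copies of a harmonic function in a cone and then lift the result by two derivatives. The small exponent comes here from concentration of measure.

\begin{proof}[Proof of Theorem \ref{sharp}]
Write $x=(x',x'')\in\R^{d/2}\times\R^{d/2}$, and let $L_\pm=(I\pm kJ):D^2$. The substitution $x'=\sqrt{1+k}\,z'$, $x''=\sqrt{1-k}\,z''$ turns $L_+$ into the Laplacian. It turns the cone $\mathcal C=\{|x'|>|x''|\}$ into the cone over
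\[
\Omega=\{z\in\mathbb S^{d-1}\ :\ q(z)>-k\},\qquad q(z):=z\cdot Jz .
\]
The function $q$ is $2$-Lipschitz on the sphere and has median zero. By L\'evy's concentration inequality, the set $\{q<-k/2\}$ has normalized measure at most
\[
e^{-(d-2)k^2/32}\le e^{-\kappa^2/64}.
\]
Testing with $\min\{1,(2+2q/k)^+\}$, we see that the first Dirichlet eigenvalue of $\Omega$ satisfies $\lambda_1\le32k^{-2}e^{-\kappa^2/64}$. Define $\mu>0$ by $\mu(\mu+d-2)=\lambda_1$. Then
\[
\mu\le64\kappa^{-2}e^{-\kappa^2/64}\le e^{-\kappa^2/64}<1 .
\]

The first eigenfunction gives a function $v$ that is homogeneous of degree $\mu$, positive in $\mathcal C$ and zero on $\partial\mathcal C$. It satisfies $L_+v=0$ in $\mathcal C$ and depends only on $|x'|$ and $|x''|$. Extend it to $\R^d$ by $v(x',x'')=-v(x'',x')$. Then $L_-v=0$ outside $\overline{\mathcal C}$. Being an odd reflection, $v$ is locally $C^{1,1}$ away from the origin, and by homogeneity $v\in W^{2,2}_{\rm loc}(\R^d)$. Thus
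\begin{equation}\label{lin}
\big(I+k\,\mathrm{sgn}(v)\,J\big):D^2v=0\quad\text{almost everywhere}.
\end{equation}
Away from the origin, this implies the Pucci inequalities in the viscosity sense. At the origin, no smooth function touches $v$ from above or below, since $v$ changes sign and $\mu<1$.

The unit normal $\nu$ to $\partial\mathcal C$ satisfies $\nu\cdot J\nu=0$. Hence the distribution $J:D^2|v|$ has no part concentrated on $\partial\mathcal C\setminus\{0\}$, and by homogeneity it has none at the origin. So \eqref{lin} can be written as
\[
\Delta v+k\,J:D^2|v|=0\quad\text{in the sense of distributions}.
\]
Since $2+\mu$ is not an integer, there is $u\in C^{2,\mu}_{\rm loc}(\R^d)$, homogeneous of degree $2+\mu$, with $\Delta u=-k|v|$. Then $J:D^2u-v$ is harmonic in $\R^d$ and homogeneous of degree $\mu\in(0,1)$, so it vanishes. Hence $J:D^2u=v$ and $F(D^2u)=0$. Finally, $DF(D^2u)=I+k\,\mathrm{sgn}(v)\,J$ almost everywhere, so \eqref{lin} is the linearized equation.
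\end{proof}

\end{document}
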